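\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\un}{\mathsf{u}}
\newcommand{\st}{\mathsf{s}}

\title{Smoothed Analysis of Howard's Policy Iteration\\ on Deterministic MDPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Howard's policy iteration is a standard algorithm for Markov decision processes (MDPs). On deterministic MDPs, where it solves the maximum mean cycle problem, it is among the fastest methods in experiments, although its worst-case running time was recently shown to be exponential. Modified versions of the algorithm have polynomial smoothed complexity on deterministic instances, and the known smoothed lower bound for the original algorithm needs stochastic transitions. The smoothed complexity of the original algorithm on deterministic MDPs has remained open.

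We prove that it is not polynomial. For a constant $c>0$, we give $n$-node graphs on which the algorithm, started from the myopic policy, performs at least $2^{n^c}$ iterations with high probability when all rewards are independent and uniform on $[0,1]$. The proof makes the algorithm measure its own random rewards to exponential precision, and then visit cycles in a very slowly improving order. The bound also holds for Gaussian perturbations with a fixed initial policy, for discount factors close to $1$, and for strategy iteration on two-player games.
\end{abstract}

\section{Introduction}
Policy iteration was introduced by Howard~\cite{howard} in 1960. It keeps one action for each state, evaluates the resulting policy, and then switches all states simultaneously to their best actions. When transitions are deterministic, the input is a directed graph with rewards on its edges, and the task is to lead every node to a cycle of maximum mean reward. In experiments on this problem, policy iteration typically needs very few iterations~\cite{cochet,dasdan}.

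For many years, the best lower bound on deterministic MDPs was quadratic~\cite{hansenzwick}. Zhong and Ye~\cite{zhongye} have now proved an exponential one, so worst-case analysis cannot account for the experiments. The natural next tool is the {\em smoothed analysis} of Spielman and Teng~\cite{spielman}, in which the numbers in an adversarial input are randomly perturbed.

The known smoothed results point in two directions. Christ and Yannakakis~\cite{christ} proved a lower bound of $2^{\Omega(n^{1/3})}$ for Howard's algorithm on stochastic MDPs, under perturbations of inverse polynomial size. Their gadgets use random transitions to simulate exponentially large and small numbers. Loff and Skomra~\cite{loff24} pointed out that this result need not carry over to deterministic instances. They gave a variant of policy iteration, with a changing discount factor, that runs in smoothed polynomial time on deterministic ergodic games. Variants with such guarantees are now known for all graphs~\cite{asadi,loff26}.

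One case lies between these results: \textbf{Does Howard's unmodified algorithm have polynomial smoothed complexity on deterministic MDPs?}

In this paper, we show that it does not, even when the adversary chooses nothing but the graph.

\subsection{Our contributions}
\noindent\textbf{Main results}. We prove the following lower bound.
\begin{theorem}[Informally, Theorem~\ref{thm:main}]
There are $n$-node graphs on which Howard's algorithm performs $2^{n^{\Omega(1)}}$ iterations with high probability, when the rewards are independent and uniform on $[0,1]$.
\end{theorem}

Hence the smoothed complexity is $2^{n^{\Omega(1)}}$ for every density bound $\kappa\ge1$. Theorem~\ref{thm:additive} gives the same bound for additive noise, including Gaussian noise, with a fixed initial policy and at most five actions per state. Section~\ref{sec:discount} transfers both results to discounted MDPs and games.

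Unlike~\cite{christ}, we need no random transitions, and the noise may have constant size. Unlike~\cite{zhongye}, we need no control over the rewards. Our exponent is small, and we do not try to optimize it.

\noindent\textbf{Our techniques}. In Chen and Yao's analysis of inconsistent A*~\cite{chenyao}, the paths that a label-correcting algorithm holds along the way are Pareto-optimal in two criteria, their weight and their order of discovery. Our construction relates to this picture in two ways. First, the earliest path is Pareto-optimal whatever its weight. We build a race among exponentially many paths, and decide the winner by timing alone. This lets a Boolean circuit, simulated by the algorithm itself, choose the next cycle. Second, the counting argument used in~\cite{chenyao} shows that an order fixed in advance has only polynomially many Pareto optima. So the circuit has to learn the noise and adapt the order to it.

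The difficulty is that the circuit advances by one step only when a better cycle is found. We resolve this by bootstrapping. Knowing the rewards to precision $2^{-k}$ yields about $2^k$ improving cycles. These pay for a search of about $2^k$ steps, and the search finds the comparisons that raise the precision to $2^{-k-1}$.

\subsection{Related work}
\noindent\textbf{Theoretical analysis of policy iteration}. Exponential worst-case bounds were proved by Friedmann~\cite{friedmann} for games and by Fearnley~\cite{fearnley} for stochastic MDPs. With discount factor $\gamma$, the number of iterations is polynomial in the size of the graph and $1/(1-\gamma)$~\cite{ye,hmz}. Dantzig's single-switch rule is strongly polynomial on deterministic MDPs~\cite{postye}. Slowing an algorithm down with a chain of nodes goes back to Friedmann's deceleration lanes. Fearnley and Savani~\cite{fs} made all-switches strategy improvement evaluate circuits, using two players and unperturbed inputs.

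\noindent\textbf{Smoothed analysis of algorithms}. The gap method for counting Pareto optima is due to Beier and V\"ocking~\cite{bv} and Beier, R\"oglin and V\"ocking~\cite{brv}. Michel and Scott~\cite{michel} proved a superpolynomial smoothed bound for 3-FLIP local search by exploiting cancellations among random weights. That random subset sums approximate targets exponentially well is a theorem of Lueker~\cite{lueker}. Our learning procedure follows the principle of margin-based active learning~\cite{balcan}, which is to query only points near the current estimate of a hyperplane. We prove the versions of these tools that we need.

\section{Preliminaries}
\noindent\textbf{Problem formulation}. A deterministic MDP is a directed graph with $n$ nodes, $m$ edges, and a reward $r_e$ on each edge. Edges are actions, so loops and parallel edges are allowed. Every node has an outgoing edge. A {\em policy} $\pi$ selects one outgoing edge at each node. The {\em gain} $g(v)$ is the mean reward of the cycle reached from $v$ under $\pi$. The {\em bias} $h$ satisfies $h(u)=r_e-g(v)+h(v)$ for every selected edge $e=(u,v)$, which determines it up to one constant per cycle. The goal is to maximize the gain of every node.

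\noindent\textbf{Howard's algorithm}. Algorithm~\ref{alg:howard} is the mean-payoff form of the algorithm, as in~\cite{hansenzwick}. Lemma~\ref{lmm:discount} shows that it is also the limit of the discounted form. The {\em myopic} initial policy selects an edge of largest reward at each node. Applying one increasing affine map to all rewards does not change the run.

\begin{algorithm}[htb]
\caption{Howard's policy iteration.}\label{alg:howard}
\begin{algorithmic}[1]
\Require A deterministic MDP and an initial policy $\pi$.
\Repeat
\State Compute the gain $g$ and the bias $h$ of $\pi$;
\State Give each edge $e=(u,v)$ the {\em appraisal} $\big(g(v),\ r_e-g(v)+h(v)\big)$;
\State At all nodes simultaneously, select an edge of lexicographically largest appraisal;
\Until{$\pi$ does not change}
\end{algorithmic}
\end{algorithm}

\noindent\textbf{Smoothed analysis model}. In a {\em $\kappa$-smoothed} instance, an adversary fixes the graph and a density $[0,1]\to[0,\kappa]$ for each edge. The rewards are then drawn independently. The smoothed complexity is the largest expected number of iterations that the adversary can force. Uniform rewards are $\kappa$-smoothed for every $\kappa\ge1$.

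\noindent\textbf{On tie-breaking}. A node keeps its current edge if that edge has the largest appraisal. Other ties may be broken arbitrarily. We never compare different cycles of equal mean, so the normalization of $h$ is irrelevant.

\section{Smoothed Analysis}
We prove the following two theorems. In both, $c>0$ is an absolute constant and $n$ is sufficiently large.
\begin{theorem}\label{thm:main}
There is a graph with $n$ nodes such that, if the rewards are independent and uniform on $[0,1]$, then Algorithm~\ref{alg:howard} started from the myopic policy performs at least $2^{n^c}$ iterations with probability at least $1-n^{-c}$.
\end{theorem}
\begin{theorem}\label{thm:additive}
Let $\nu$ be any distribution on $[-\frac14,\frac14]$, or a centered Gaussian of variance at most $1$. There are a graph with $n$ nodes and out-degree at most $5$, base rewards in $[\frac14,\frac34]$, and a policy $\pi_0$ with the following property. If an independent sample of $\nu$ is added to each reward, then Algorithm~\ref{alg:howard} started from $\pi_0$ performs at least $2^{n^c}$ iterations with probability at least $1-2^{-n^c}$.
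\end{theorem}

\noindent\textbf{Notation}. The construction has one large integer parameter $K$. It has size $\poly(K)$ and forces $2^{K/2}$ iterations. For a vector $x$ and a set $S$ of indices, $x(S)=\sum_{j\in S}x_j$.

\subsection{Pareto conditions for cycles}
In a list of cycles, call a cycle a {\em record} if its mean exceeds the means of all earlier ones. The records are the Pareto optima with respect to mean and position. The next lemma is the argument of~\cite{brv,chenyao} applied to cycles. It shows that no long improving sequence of cycles can be chosen before the noise.

\begin{lemma}\label{lmm:pareto}
In a $\kappa$-smoothed instance, a fixed list of distinct cycles has at most $n+n^2m\kappa$ records in expectation.
\end{lemma}
\begin{proof}
A record is also a record among the cycles of its own length, so consider only cycles of length $\ell$. Cut $[0,\ell]$ into intervals of length $\eps$. For an interval $I$ and an edge $e$, let $P$ be the first cycle that avoids $e$ and has total reward above $I$. Let $Q$ be the heaviest cycle that contains $e$ and precedes $P$. Neither choice depends on $r_e$. Hence $Q$ exists and satisfies $r(Q)\in I$ with probability at most $\kappa\eps$.

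As $\eps\to0$, the probability that two cycles share an interval vanishes. If none do, take consecutive records $C,C'$, an edge $e\in C\setminus C'$, and the interval containing $r(C)$. Then $P=C'$ and $Q=C$. So there are at most $1+m\ell\kappa$ records of length $\ell$ in expectation, and we sum over $\ell\le n$.
\end{proof}

We now consider a version of the same process with one bit of feedback.

\begin{definition}[Record game]
There are two sides $a\in\{0,1\}$ with disjoint sets of {\em coordinates}. The hidden data are a number $\xi_j$ for each coordinate, two {\em bonuses} $b_a>0$, and {\em offsets} $o_a(q)$ for integers $0\le q<\Lambda$, where $\Lambda$ is a power of two. The {\em record} is initially $o_1(1)$.

In phase $t=0,1,\dots$, side $a=t\bmod2$ proposes an {\em epoch} $q$ and a set $S$ of its own coordinates. The {\em value} of the proposal is $o_a(q)+\xi(S)$. If the value exceeds the record, the proposal is {\em accepted} and its value becomes the record. Otherwise it is {\em rejected}, and its value plus $b_a$ becomes the record. The phase is {\em legal} if the record strictly increases. One player controls both sides and sees only which proposals are rejected.
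\end{definition}

The player will be a {\em network} of one-bit {\em cells}. One cell, the {\em flag}, holds $1$ exactly when the previous proposal was rejected. After each phase, every other cell becomes the OR or the NOR of the old contents of at most two cells, its {\em inputs}. One cell is a NOR without inputs and always holds $1$. We write a proposal as a bit string, with one bit for each coordinate and each binary digit of $q$. For each bit $j$ there are two {\em output cells} $(j,0)$ and $(j,1)$. Exactly one of them must hold $1$, and it specifies the proposed bit.

\subsection{Howard's algorithm plays the record game}
Given a network, we define the {\em core graph} $G_0$, with $n_0$ nodes. It has two identical sides, each with a {\em hub} node.

\noindent\textbf{Lanes}. A {\em lane} consists of nodes $p_1,\dots,p_{16}$ and {\em forward edges} $p_i\to p_{i-1}$. Here $p_0$ is a node outside the lane, its {\em foot}. The last node is its {\em top}. A lane has type OR or NOR, and has at most two {\em input lanes}, which lie on the other side. Each side also has one special lane with only three nodes and no inputs, the {\em timer}. Its foot is the hub.

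For each cell, each side has a lane of the same type whose foot is the hub. Its inputs are the other side's lanes for the inputs of the cell. The lane of the flag has type OR, and its input is the other side's timer.

\noindent\textbf{Registers}. Each side has a chain of {\em links}, one for each bit of a proposal, followed by a {\em bonus link}. Link $j$ has a {\em junction} node $J_j$ and two OR lanes, numbered $0$ and $1$. Both have foot $J_{j-1}$, where $J_0$ is the hub. Forward edges lead from $J_j$ to the two tops, so there are two {\em routes} from $J_j$ to $J_{j-1}$. The input of lane $x$ is the other side's lane for the output cell $(j,x)$. In the bonus link, the input of lane $0$ is the other side's lane for the constant cell, and the input of lane $1$ is the other side's timer.

The hub has a {\em closing edge} to the last junction. This edge and one route per link form a {\em register cycle}. All register cycles have the same length $L\ge18$. Put $R=4L$. Let $d(u)<L$ be the number of forward edges from a node $u$ to its hub.

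\noindent\textbf{Integer rewards}. Forward and closing edges have reward $0$. Each hub has an edge of reward $-2R$ to the other hub. Let $u$ be any other node, and let $i$ be its index in its lane, with $i=0$ for a junction. Then $u$ has
\begin{itemize}
\item a {\em home edge} to its own hub, of reward $-2R+i$;
\item an {\em away edge} to the other hub, of reward $-2R+\alpha(u)$;
\item an {\em input edge} to the top of each input lane of its lane, of reward $-2R+\beta(u)$.
\end{itemize}
\begin{center}
\begin{tabular}{c|cccc}
 & OR lane & NOR lane & timer & junction\\\hline
$\alpha(u)$ & $-R+i$ & $-d(u)$ & $i$ & $-d(u)$\\
$\beta(u)$ & $-d(u)$ & $i$ & -- & --
\end{tabular}
\end{center}
All out-degrees are at most $5$.

\noindent\textbf{The associated game}. Assume that each actual reward is within $1/(20n_0)$ of its integer reward, and fix a unit $U>0$. For a coordinate $j$, let $U\xi_j$ be the reward of route $1$ minus that of route $0$ in the link of $j$ on its own side. Define $Ub_a$ in the same way from the bonus link, and assume $b_a>0$. Let $Uo_a(q)$ be the reward of the register cycle on side $a$ that encodes $(q,\emptyset)$ and uses route $0$ of the bonus link. Then the cycle of any proposal has reward $U$ times its value.

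A lane is {\em on} if all its nodes select forward edges. It is {\em off} if, for some $0\le i\le6$, its first $i$ nodes select forward edges and the others select edges to the other side.

\begin{definition}[Ready policies]
In phase $t$, call side $t\bmod2$ {\em passive} and the other side {\em active}. A policy is {\em ready for phase $t$} if the following hold.
\begin{enumerate}
\item It contains a register cycle on each side. The active one has the larger reward, equal to $U$ times the record. Passive nodes select only edges within their side.
\item On the active side, the lane of a cell is on if the cell holds $1$, and off otherwise. All nodes of the active timer select away edges.
\item Active register lanes outside the cycle are off, except that lane $0$ of the bonus link may be on.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lmm:phase}
Suppose that a policy is ready for phase $t$ and that this phase is legal. Then Algorithm~\ref{alg:howard} reaches a policy that is ready for phase $t+1$. This takes $3$ iterations if the proposal is accepted, and $7$ if it is rejected.
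\end{lemma}
\begin{proof}
Time $i$ refers to the policy after $i$ iterations. If the walk from a node reaches the active hub, let the {\em height} of the node be the sum of the integer rewards up to the first visit. The height of an edge into such a node is its integer reward plus the height of its head. The active cycle has $|g|\le1/(20n_0)$. With $h=0$ at the active hub, the second entry of an appraisal is thus within $1/10$ of the height. So among its edges into nodes of the larger gain, a node selects one of maximum height.

We describe the two sides by a joint induction on time. From time $1$ until the passive hub selects its closing edge, the active cycle will be the only cycle.

\noindent\textbf{The active side}. At time $0$, the nodes of larger gain are the active hub, the active junctions, and the active lane nodes that select forward edges. All have height $0$. Edges to the passive side have the smaller gain at time $0$. Later, passive nodes have height at most $-2R+16$, so these edges have height at most $-4R+32$. Thus they always lose to home edges.

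At time $1$, the first non-forward node of each lane selects its forward edge, and the nodes above it select home edges. If $p_{i-1}$ selects its home edge, then the forward edge of $p_i$ has height $-2R+i-1$ and loses to the home edge of $p_i$. Hence the forward part of a lane grows by exactly one node per iteration. At times $1,\dots,7$, the top of a lane that was off has height $-2R+16$, because $6+7<16$. The top of a lane that was on has height $0$. The top of the timer has height $-2R+3$ at times $1$ and $2$, and height $0$ from time $3$.

The active cycle does not change. Its only possible competitor of height $0$ is route $0$ of the bonus link, which is lighter than route $1$.

\noindent\textbf{The passive side}. Here we add $2R$ to all heights. At time $1$, the passive hub selects its edge to the active hub and has height $0$. An away edge has height $\alpha(u)>-R$. An input edge to a top of height $0$ has height $\beta(u)>\alpha(u)$. Home edges and all other input edges have the smaller gain at time $0$, and later have height at most $-2R+32<-R$. They are never selected. So at time $1$ there are three kinds of non-hub nodes.
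\begin{itemize}
\item {\em Fast nodes} have height $-d(u)$. These are the junctions, the nodes of OR lanes with an input that is on, and the nodes of NOR lanes with no such input. Each has a forward edge of height $-d(u)+1$, and for a junction this edge enters the proposed route (route $0$ in the bonus link). All fast nodes select these edges at time $2$, and from then on have height $0$.
\item {\em Blocked nodes} have height $i$. They form the timer and the other NOR lanes. Their forward edges have height $i-1$, so they keep selecting edges to the active side.
\item {\em Slow nodes} have height $-R+i$. They form the other OR lanes. The foot of such a lane has height at least $-L>-R+16$. As on the active side, the forward part grows by one node per iteration, starting at time $2$.
\end{itemize}

At time $1$, the closing edge of the passive hub has negative height. At time $2$, the walk from the last junction follows the proposed register cycle $C$ to the hub. The appraisal of the closing edge then exceeds that of the current edge by $\sum_{e\in C}(r_e-g)$. This is $U$ times the difference between the proposed value and the record.

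\noindent\textbf{Case 1}: The proposal is accepted. The hub closes $C$ at time $3$. Fast lanes are on, and the other cell and register lanes are off. In particular, the flag is off. The policy is ready for phase $t+1$.

\noindent\textbf{Case 2}: The proposal is rejected. The hub keeps its edge. The active timer, whose top has height $0$ from time $3$, is an input of only two lanes: the flag and lane $1$ of the bonus link. At time $4$, their first three nodes select forward edges and the others select input edges, of height $-d(u)$. At time $5$, both lanes are on. At time $6$, the bonus junction selects the heavier route $1$. Since the phase is legal, the hub closes the new cycle at time $7$. The remaining slow lanes then have six forward nodes and are off. Again the policy is ready for phase $t+1$.
\end{proof}

A network evaluates only one layer of gates per phase. To allow more computation, we group phases into {\em rounds} of length $\Delta$. A {\em controller} consists of two Boolean circuits $F$ and $X$. It has a state $M_i$ in round $i$, proposes $X(M_i,\tau)$ in phase $i\Delta+\tau$ for $0\le\tau<\Delta$, and updates
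$$M_{i+1}=F(M_i,A_{i-1}).$$
Here $A_i$ lists the outcomes of the last four phases of round $i$, and $A_{-1}=0$. Thus an outcome can be used two rounds later. The input $\tau$ has $K$ bits.

\begin{lemma}\label{lmm:network}
For a controller of size $\poly(K)$, there are an even $\Delta=\poly(K)$, $\Delta\ge6$, and a network with $\poly(K)$ cells such that, for every $M_0$, some initial cell contents make the network play as the controller does.
\end{lemma}
\begin{proof}
For $t=i\Delta+\tau$, let $Y_t$ consist of $M_i$, $\tau$, and the bits of $X(M_i,\tau)$ with their negations. A chain of one-input OR cells after the flag stores the last $2\Delta$ outcomes. From these outcomes and $Y_t$, a circuit computes $Y_{t+\Delta}$: it uses $\tau$ to select $A_{i-1}$, and applies $F$ and then $X$. With NOR gates of fan-in at most two, this circuit has size $\poly(K,\Delta)$ and depth $\poly(K)+O(\log\Delta)$. Choose an even $\Delta=\poly(K)$ exceeding both this depth and $5$.

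Insert one-input OR gates so that every wire joins consecutive levels and the outputs lie on level $\Delta$. Make each gate a cell, and let level $1$ read $Y_t$ from level $\Delta$. By adding a bit to the state, we may assume that $M_0=F(M_{-1},0)$ for some $M_{-1}$. This defines $Y_{-\Delta},\dots,Y_{-1}$. Initialize level $j$ with its values on the input $(Y_{-j},0)$, and the stored outcomes with $0$. Then level $\Delta$ holds $Y_t$ in every phase $t\ge0$.
\end{proof}

\subsection{Smoothed analysis of the record game}
We now design a controller that plays exponentially many legal phases. Put $\lambda=1/(100K\Delta)$. The controller works in {\em stages}. In stage $k$ we write
$$\eps=2^{-k},\qquad \delta=\eps/64,\qquad \eta=4K^2\eps.$$
The first stage $k_0$ is the least $k$ with $\eta\le\lambda/100$. The numbers $\Delta$ and $k_0$ are stored in the state, so the circuits $F$ and $X$ will not depend on them.

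\noindent\textbf{Coordinates}. Each coordinate has a {\em nominal value} $\omega_j$. Side $0$ has a {\em unit} coordinate with $\omega_\un=1$ and a {\em step} coordinate with $\omega_\st=1/2$.

Let $k_1=\lceil\log_2(176K^2)\rceil\le k_0$. For each $k_1\le k\le K$ there is a {\em kit} of further coordinates. Kit $k$ has $k$ {\em ruler groups} on each side, and five more groups $\Gamma_0,\dots,\Gamma_4$ on side $1$. Each group has $K^4$ {\em blocks}. A block has four {\em leading} coordinates with $\omega_j$ uniform on $[-\frac14,\frac14]$, and $k-k_1$ {\em trailing} coordinates with $\omega_j$ uniform on $[-\frac1{20K},\frac1{20K}]$. These values are independent. An {\em item} of a block consists of its leading coordinates and any subset of its trailing ones. It has at most $K$ elements.

Call the hidden data {\em regular} if, for all $j$, $a$ and $q$,
\begin{gather*}
\xi_\un=1,\qquad |\xi_j-\omega_j|\le2^{-k_0-1},\qquad 4\lambda\le b_a\le6\lambda,\\
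|o_1(q)-o_0(q)|\le\lambda/2,\qquad o_0(q+1)\ge o_0(q)+4.
\end{gather*}
Put $\theta_j=\xi_j$ on side $1$ and $\theta_j=-\xi_j$ on side $0$. Call the data {\em rich} if the following holds for every kit $k$, every group in it, and every {\em target} $v\in\delta\Z\cap[-\frac34,\frac34]$. Some block of the group has an item $I$ with $|\theta(I)-v|\le\delta$, and with $|\theta(I')-\theta(I)|>4K\eps$ for all other items $I'$ of that block.

\begin{lemma}\label{lmm:rich}
Suppose that $\xi_j=\vartheta\omega_j+z_j$ for fixed numbers with $|\vartheta-1|,|z_j|\le K^{-2}$. Then the data are rich with probability $1-e^{-\Omega(K^2)}$ over $\omega$.
\end{lemma}
\begin{proof}
Fix a block of kit $k$ and a target $v$. Each trailing $\theta_j$ has density at most $11K$. So two given items have values within $4K\eps$ of each other with probability at most $88K^2\eps$. There are $2^{k-k_1}$ items, and hence each is separated from all others with probability at least $1/2$. This event depends only on the trailing coordinates. Condition on them.

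All sums of trailing values lie in $[-0.06,0.06]$. The sum of the leading values has density at least an absolute constant $c_0>0$ on $[-0.82,0.82]$. Thus each separated item falls within $\delta$ of $v$ with probability at least $2\delta c_0$, and these events are disjoint. The block therefore has the required item with probability at least $2^{k-k_1}\delta c_0=\Omega(K^{-2})$. The $K^4$ blocks are independent. A union bound over the $2^{O(K)}$ groups and targets finishes the proof.
\end{proof}

For the rest of this subsection, fix regular and rich data.

\noindent\textbf{Estimates and rulers}. Stage $k$ starts with an {\em estimate} $\hat\theta$. It has $\hat\theta_\un=-1$, and error at most $\eps$ on $\st$ and on each coordinate of the kits $k,\dots,K$. The {\em candidate} of a block for a target $v$ is an item minimizing $|\hat\theta(I)-v|$. The item given by richness has $|\hat\theta(I)-v|\le\delta+K\eps$, while the other items of its block have $|\hat\theta(I')-v|>3K\eps-\delta$. Therefore:
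\begin{equation}\label{eq:candidate}
\text{each group of kit $k$ has a candidate $I$ for $v$ with }|\theta(I)-v|\le\delta.
\end{equation}
The controller does not know which block supplies it.

In the $i$-th ruler group, use the target $2^{-i}$ on side $1$ and $-2^{-i}$ on side $0$. Keep the candidate whose estimate is closest to the target. Its $\xi$-value is within $\delta+2K\eps\le3K\eps$ of $2^{-i}$. These $2k$ items form the {\em ruler} of stage $k$. For $p\in[0,1)$, let $B_a(p)$ be the union of the items on side $a$ selected by the first $k$ binary digits of $p$. Then
\begin{equation}\label{eq:ruler}
|\xi(B_a(p))-p|\le3K^2\eps+\eps\le\eta.
\end{equation}

\noindent\textbf{Calibration}. The controller uses the epochs $q=2,3,\dots$ in order, each for a whole number of rounds. Within epoch $q$, we measure values from $o_0(q)$ and put $o=o_1(q)-o_0(q)$. All records in the epoch will be below $3$. The next epoch starts by proposing the empty set, which is then accepted.

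A {\em duel} is an accepted proposal $S_0$ of side $0$ followed by a proposal $S_1$ of side $1$. Its {\em margin} is $o+\theta(S_0\cup S_1)$. The second proposal is accepted exactly when the margin is positive, and its phase is legal if the margin exceeds $-4\lambda$.

Every epoch begins with rounds $0,\dots,2K$, which locate $o$. In phase $i$ of the epoch, side $a$ by default proposes $B_a(10\lambda i)$. This has value within $\lambda$ of $10\lambda i$, and $10\lambda i\le1/4$ for $i<(2K+2)\Delta$. Each odd round instead ends with a duel between $B_0(10\lambda i)$ and $B_1(10\lambda i+y)$. Here $y$ is the midpoint of a search interval, initially $[-\lambda,\lambda]$. The margin is within $2\eta$ of $o+y$, so its absolute value is at most $2\lambda$. The duel is thus legal and leaves the record below $10\lambda i+7\lambda$. It follows that all default proposals are accepted.

We keep the lower half of the interval after an acceptance, and the upper half after a rejection. Then $-o$ stays within $2\eta$ of the interval. After $K$ duels the interval is shorter than $\eta$. So in round $2K+1$ the controller knows a number $y\in[-\lambda,\lambda]$ with
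\begin{equation}\label{eq:offset}
|o+y|\le3\eta.
\end{equation}
The epoch now continues in one of two ways.

\noindent\textbf{Clock epochs}. The controller plays $\lfloor1/(40\eta\Delta)\rfloor\ge1/(80\eta\Delta)$ further rounds. In their $i$-th phase, put $p=\frac12+10\eta i$. Side $0$ proposes $B_0(p)$, or side $1$ proposes $B_1(p+y)$, according to whose turn it is. By~\eqref{eq:ruler} and~\eqref{eq:offset}, the value is within $4\eta$ of $p$, so every proposal is accepted.

The controller uses each of these rounds to examine one item in an exhaustive search for candidates. A search of $2^k\poly(K)$ steps therefore takes only $\Delta\cdot\poly(K)$ clock epochs.

\noindent\textbf{Test epochs}. A test epoch tries to find the sign of $\theta(T)$ for a set $T$. We first specify these sets. Let $\mathcal J$ consist of $\st$ and the coordinates of all later kits. On $\delta\Z\cap[-\frac13,\frac23]$, define
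$$\varphi(v)=\begin{cases}-2v,&v\le1/6,\\1-2v,&v>1/6.\end{cases}$$
This maps the set into itself. After $k+6$ applications the result is an integer, and hence $0$. Let $\mathcal V$ be the closure under $\varphi$ of the set of $v\in\delta\Z$ with $|v+\hat\theta_j|\le2\eps$ for some $j\in\mathcal J$. By regularity, these points lie in the domain of $\varphi$.

A {\em probe} is a candidate from $\Gamma_0,\dots,\Gamma_3$ for a target in $\mathcal V+\{0,\pm14\delta\}$. A {\em test set} $T$ is the union of $\{\st\}$, at most one probe from each of these four groups, and at most one more coordinate from $\mathcal J\cup\{\un\}$, subject to $|\hat\theta(T)|\le\lambda$. There are $\poly(K)$ test sets. Any union of this form has at most $4K+2$ elements, so $|\theta(T)-\hat\theta(T)|\le\eta$.

To test $T$, choose a random $v\in\delta\Z\cap[-6\eta,6\eta]$ and a random block of $\Gamma_4$. Using $K$ fresh coins, we give each of the $O(K^6)$ pairs probability $\Omega(K^{-6})$. Let $I$ be the candidate of this block for $v$, and replace it by $\emptyset$ if $|\hat\theta(I)|>7\eta$. Round $2K+1$ is the last round of the epoch. It consists of default proposals followed by two duels. The first is between $B_0(\frac12)$ and $B_1(\frac12+y)\cup I$. The second uses the same sets, with each coordinate of $T$ added on its own side. The two margins differ by $\theta(T)$. If the outcomes differ, the controller has learned the sign of $\theta(T)$.

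\begin{lemma}\label{lmm:test}
All phases of a test epoch are legal, and a learned sign is always correct. If $|\theta(T)|\ge4\delta$, the sign is learned with probability $\Omega(K^{-6})$, conditionally on all earlier coins.
\end{lemma}
\begin{proof}
The first margin is $x+\theta(I)$, where $x$ does not depend on the fresh coins. We have $|x|\le5\eta$ by~\eqref{eq:ruler} and~\eqref{eq:offset}, and $|\theta(I)|\le8\eta$. So the first duel is legal and leaves the record below $\frac12+7\lambda$. The part of $T$ on side $0$ has $\xi$-value between $0.2$ and $1.6$, so the next proposal is accepted. The second margin has absolute value at most $14\eta+\lambda<4\lambda$. Hence the second duel is legal, and the record stays below $3$. If exactly one of the margins is positive, this determines the sign of their difference.

If $\theta(T)\ge4\delta$, consider a $v$ with $x+v\in[-2\delta,-\delta]$. If $\theta(T)\le-4\delta$, consider a $v$ with $x+v\in[2\delta,3\delta]$. In both cases $|v|\le6\eta$, and the candidate given by~\eqref{eq:candidate} is not discarded. With this candidate, the first margin lies in $[-3\delta,0]$ or in $[\delta,4\delta]$, respectively. The two outcomes then differ.
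\end{proof}

The next lemma shows that these signs halve the error of the estimate.

\begin{lemma}\label{lmm:refine}
Let $\theta'$ satisfy $\theta'_\un=-1$, and $\theta'(T)\theta(T)\ge0$ for every test set with $|\theta(T)|\ge4\delta$. Then $|\theta'_j-\theta_j|\le\eps/2$ for all $j\in\mathcal J$.
\end{lemma}
\begin{proof}
Throughout, $\chi\in\{-1,1\}$ is a sign.

\noindent\textbf{Step 1}: Let $S$ be a union of at most one probe from each of $\Gamma_1,\Gamma_2,\Gamma_3$ and at most one coordinate from $\mathcal J\cup\{\un\}$. We show that
\begin{equation}\label{eq:sign}
\chi\theta(S)\in[11\delta,45\delta]\quad\Longrightarrow\quad\chi\theta'(S)\ge0.
\end{equation}
If $\st\in S$, then $S$ is a test set and we are done. Otherwise, choose $v\in\delta\Z$ with $-\chi(\theta_\st+v)\in[5\delta,6\delta]$. Then $v\in\mathcal V$. By~\eqref{eq:candidate}, there is a probe $I$ from $\Gamma_0$ such that $T=\{\st\}\cup I$ has $-\chi\theta(T)\in[4\delta,7\delta]$. It follows that $\chi\theta(T\cup S)\in[4\delta,41\delta]$. Both $T$ and $T\cup S$ are test sets, since $\eps+\eta\le\lambda$. Thus $\chi\theta'(T)\le0\le\chi\theta'(T\cup S)$, which gives~\eqref{eq:sign}.

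\noindent\textbf{Step 2}: We show that for each $v\in\mathcal V$ and each $\chi$ there is a set $I$, either empty or a probe from $\Gamma_1,\Gamma_2,\Gamma_3$, with
\begin{equation}\label{eq:witness}
|\theta(I)-v|\le15\delta\qquad\text{and}\qquad\chi\theta'(I)\ge\chi v.
\end{equation}
We use induction on the number of applications of $\varphi$ that take $v$ to $0$. For $v=0$, take $I=\emptyset$. Otherwise, write $\varphi(v)=i-2v$ with $i\in\{0,1\}$, and let $I'$ satisfy~\eqref{eq:witness} for $\varphi(v)$ and $-\chi$. From two of the three groups not used by $I'$, take probes $I_1,I_2$ with $\theta$-values within $\delta$ of $v+14\chi\delta$. Let $S=I_1\cup I_2\cup I'$, with $\un$ added if $i=1$. Then $\theta(S)$ is within $17\delta$ of $28\chi\delta$. By~\eqref{eq:sign},
$$\chi\theta'(I_1)+\chi\theta'(I_2)\ge\chi\big(i-\theta'(I')\big)\ge\chi\big(i-\varphi(v)\big)=2\chi v.$$
So one of $I_1,I_2$ satisfies~\eqref{eq:witness}.

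\noindent\textbf{Step 3}: Given $j\in\mathcal J$, choose $v\in\delta\Z$ with $\chi(\theta_j+v)\in[26\delta,27\delta]$. Then $v\in\mathcal V$. Let $I$ satisfy~\eqref{eq:witness} for $v$ and $-\chi$. We have $\chi\theta(\{j\}\cup I)\in[11\delta,42\delta]$, so~\eqref{eq:sign} gives
$$\chi\theta'_j\ge-\chi\theta'(I)\ge-\chi v\ge\chi\theta_j-27\delta.$$
This holds for both signs, and $27\delta<\eps/2$.
\end{proof}

Algorithm~\ref{alg:controller} combines these parts. Its initial estimate consists of the signed nominal values, rounded to the nearest multiples of $2^{-k_0}$. By regularity, this has error at most $2^{-k_0}$. The initial state contains this estimate, the ruler computed from it, and all the coins.

\begin{algorithm}[htb]
\caption{The controller.}\label{alg:controller}
\begin{algorithmic}[1]
\For{$k=k_0,\dots,K-1$}
\State Using clock epochs, compute all probes and all candidates of $\Gamma_4$ that a test may use;
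\State Run $K^8$ test epochs for each test set;
\State Find $\theta'$ with $\theta'_\un=-1$ that satisfies all learned signs as weak inequalities;
\State Using clock epochs with the old ruler, compute the ruler of kit $k+1$ from $\theta'$;
\State At the start of the next epoch, adopt $\theta'$ and the new ruler;
\EndFor
\State Run one clock epoch in stage $K$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lmm:controller}
Algorithm~\ref{alg:controller} is a controller of size $\poly(K)$, and $\Lambda=\poly(K)$ epochs suffice for it. On regular and rich data, it plays at least $2^{K/2}$ phases, all legal, with probability $1-e^{-\Omega(K^2)}$ over its coins.
\end{lemma}
\begin{proof}
Suppose that the estimate at the start of stage $k$ has error at most $2^{-k}$. We have seen that all phases of the stage are then legal. By Lemma~\ref{lmm:test}, line 3 learns the sign of every test set with $|\theta(T)|\ge4\delta$, except with probability $e^{-\Omega(K^2)}$. The system in line 4 is feasible, because $\theta$ satisfies it. By Lemma~\ref{lmm:refine}, every solution is a valid estimate for stage $k+1$. By induction and a union bound, the controller reaches stage $K$. Its last epoch has at least $1/(80\eta)=2^K/(320K^2)\ge2^{K/2}$ phases.

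The state holds the estimate, the rulers, $\poly(K)$ candidates, signs and coins, and counters of $O(K)$ bits. Line 4 is a linear program of size $\poly(K)$ with coefficients in $\{0,\pm1\}$, so it is solvable in time $\poly(K)$~\cite{khachiyan}. The exhaustive searches advance by one item per round. Thus the next state and each proposal are computable in time $\poly(K)$, which gives the circuits $F$ and $X$. Lemma~\ref{lmm:network} now fixes $\Delta=\poly(K)$. Hence $2^{k_0}=\poly(K)$ and $k_0<K$. Each stage uses $\Delta\cdot\poly(K)$ epochs.
\end{proof}

\subsection{Putting things together}
Let $G_0$ be the core graph for the network of this controller. It has $K\le n_0\le\poly(K)$ nodes. Put
$$\mu=\frac1{n_0^4\Lambda},\qquad\sigma=\frac{\mu\,2^{-k_0}}{n_0^2}.$$
Both are inverse polynomial in $K$. We obtain {\em base rewards} $\bar r$ from the integer rewards by adding a small amount to the first edge of route $1$ in certain links. We add $\mu\omega_j$ for coordinate $j$ on its own side. On both sides, we add $5\mu2^i$ for the digit of weight $2^i$ in the epoch, and $5\mu\lambda$ for the bonus.

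A {\em design} is a choice of the nominal values and the coins. It determines $\bar r$ and the initial cell contents. Let $\pi_0$ be the following policy. Side $0$ selects only forward and closing edges and has the cycle of $(0,\emptyset)$. Side $1$ has the cycle of $(1,\emptyset)$, the lanes of the cells holding $1$ are on, and all its other nodes select away edges.

\begin{lemma}\label{lmm:core}
Fix a vector $\zeta$ with $\|\zeta\|_\infty\le\sigma$, and give $G_0$ the rewards $\bar r+\zeta$. Then $\pi_0$ is ready for phase $0$. With probability at least $1-2^{-K}$ over the design, the first $2^{K/2}$ phases are legal.
\end{lemma}
\begin{proof}
Every reward is within $1/(20n_0)$ of its integer reward. The noise changes the reward of a cycle, or the difference of two routes, by at most $n_0\sigma=\mu2^{-k_0}/n_0$. Let $U$ be the difference of the two routes of $\un$. Then $\xi_\un=1$, and
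$$|U-\mu|,\quad|U\xi_j-\mu\omega_j|,\quad|Ub_a-5\mu\lambda|,\quad|Uo_a(q)-5\mu q|$$
are all at most $n_0\sigma$. Since $2^{-k_0}\le\lambda/(400K^2)$, the data are regular. In particular, $o_1(1)>o_0(0)$, so $\pi_0$ is ready. Moreover, $U$ and $U\xi_j-\mu\omega_j$ depend only on $\zeta$. Hence Lemma~\ref{lmm:rich} applies with $\vartheta=\mu/U$, and Lemma~\ref{lmm:controller} completes the proof.
\end{proof}

To handle large noise, we average it out. Replace every edge $e$ by a path of $\ell=\lceil n_0^4/\sigma^2\rceil$ edges, and let $Y_e$ be the total reward of this path. The new nodes have no choices, and all paths have the same length. So the old nodes make the same choices as in the old graph with rewards $Y_e$.

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Subdivide $G_0$ in this way. Give each edge on the path of $e$ the base reward $\rho_e=\frac12+\bar r_e/(100R)\in[\frac14,\frac34]$. After a common increasing affine map, $Y_e$ becomes $\bar r_e+\zeta_e$, where $\zeta_e$ is $100R$ times an average of $\ell$ centered samples of $\nu$. The law of $\zeta$ does not depend on the design. Since $R\le4n_0$, Hoeffding's inequality or the Gaussian tail bound gives $\|\zeta\|_\infty\le\sigma$ with probability $1-e^{-\Omega(n_0^2)}$.

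By Lemmas~\ref{lmm:phase} and~\ref{lmm:core}, the algorithm performs $2^{K/2}$ iterations with probability at least $1-2^{1-K}$ over the design and the noise. Some fixed design does at least as well over the noise alone. The graph has at most $K^C$ nodes for a constant $C$. Given $n$, take $K=\lfloor n^{1/C}\rfloor$ and add isolated nodes with loops.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We encode the initial policy and the base rewards in the graph.

\noindent\textbf{Step 1}: The initial policy. Phase $0$ proposes $(2,\emptyset)$, which is accepted. Let $\psi(u)$ be the height of $u$ at time $2$ of this phase, without the shift by $2R$, and add $1/2$ at the last junction of side $0$. Then $\psi$ depends only on the design, and $|\psi|\le3R$. Add a sink with a loop of base reward $-20R$. Give each node $u$ of $G_0$ exactly $n_0^2$ edges to the sink, each of base reward $\psi(u)$.

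Suppose that all rewards are within $\sigma$ of their base values, and that every node selects an edge to the sink. The gain is then below $-19R$, so every edge of $G_0$ beats the sink edges at its tail. In the next iteration, each node selects an edge $(u,v)$ of $G_0$ that maximizes its integer reward plus $\psi(v)$. These are the choices at time $3$ in Lemma~\ref{lmm:phase}, up to immaterial ties between input edges. The extra $1/2$ affects only the hub of side $0$, and makes it select its closing edge. The new policy is therefore ready for phase $1$. From then on, sink edges have lower gain than all edges of $G_0$ and play no role.

\noindent\textbf{Step 2}: The rewards. Subdivide all edges, including those at the sink, and define $\rho_e$ as above. Replace each of the last $\lfloor\ell\rho_e\rfloor$ edges on the path of $e$ by two parallel edges. Now draw all rewards uniformly from $[0,1]$.

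The myopic policy selects the better edge of each such pair, and this choice never changes. Let $Y_e$ count only the selected edges. The maximum of two uniform variables has mean $2/3$, so $\E Y_e=\ell/2+\lfloor\ell\rho_e\rfloor/6$. Define $\zeta_e$ by the common affine map
$$\bar r_e+\zeta_e=100R\Big(\frac{6Y_e}{\ell}-\frac72\Big).$$
Then $|\E\zeta_e|\le100R/\ell$, and Hoeffding's inequality gives $\|\zeta\|_\infty\le\sigma$ with probability $1-e^{-\Omega(n_0^2)}$. The first edge of a path is never doubled. So each node of $G_0$ initially selects a path to the sink with probability at least $1-5/n_0^2$. Hence Step 1 applies with probability $1-O(1/n_0)$.

\noindent\textbf{Step 3}: Averaging. The law of $\zeta_e$ now depends slightly on the design, for each of the at most $n_0$ edges of $G_0$ that carry a random $\omega_j$. For such an edge, at most $\mu\ell+1$ positions on its path are doubled in some designs and not in others. Let $W$ be the centered sum over the other positions. Given the design, $\zeta_e=(600R/\ell)(W+Z)$, where $Z$ is independent of $W$ and $\E|Z|=O(1+\sqrt{\mu\ell})$.

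Sums of independent log-concave variables are log-concave, and a log-concave density on the line with standard deviation $s$ is at most $1/s$~\cite{lovasz}. Thus $W$ has a unimodal density bounded by $O(\ell^{-1/2})$. Shifting it by $z$ changes its law by $O(|z|\ell^{-1/2})$ in total variation. So $W+Z$ and $W$ have total variation distance $O(\sqrt\mu+\ell^{-1/2})=O(n_0^{-2})$.

Consequently, for every design, the law of $\zeta$ on $G_0$ is within $O(1/n_0)$ of a single law that does not depend on the design. Apply Lemma~\ref{lmm:core} to samples of this law, and combine it with Lemma~\ref{lmm:phase} and Steps 1 and 2. The algorithm performs $2^{K/2}$ iterations with probability $1-O(1/K)$ over the design and the rewards. Fix a design that does at least as well. Its graph has $\poly(K)$ nodes, and we choose $K$ and pad the graph as before.
\end{proof}

\section{Connections to Discounted MDPs and Games}\label{sec:discount}
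For a discount factor $\gamma<1$, the value of a policy satisfies $V(u)=r_e+\gamma V(v)$ on its edges $e=(u,v)$. Howard's algorithm then uses the appraisal $r_e+\gamma V(v)$. The following is a quantitative form of the classical expansion of $V$ near $\gamma=1$.

\begin{lemma}\label{lmm:discount}
Let $n$ be large, let $m\le n^2$, and let the rewards be independent with densities at most $\kappa$, where $\kappa\ge1$. Outside an event of probability $2^{-n}$, the following holds whenever $\|r\|_\infty\le n$. For every policy and every $\gamma\in[1-2^{-n^2}/\kappa,\,1)$, the discounted algorithm makes the same switches as Algorithm~\ref{alg:howard}.
\end{lemma}
\begin{proof}
Fix a policy and distinct edges $e=(u,v)$ and $e'=(u,v')$. If $v$ and $v'$ reach different cycles, put $D=g(v)-g(v')$. Otherwise, put $D=r_e+h(v)-r_{e'}-h(v')$. In both cases, $D$ is a linear form in $r$ with a coefficient of absolute value at least $1/n$. In the second case, this is because one of $e,e'$ is outside the policy. Let $\tau=2^{-n}/(2n\kappa m^{n+2})$. By a union bound, all these forms satisfy $|D|\ge\tau$, except with probability $2^{-n}$. Algorithm~\ref{alg:howard} compares $e$ and $e'$ by the sign of $D$.

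Put $w=V-g/(1-\gamma)$. The partial sums of $r-g$ along any walk of the policy have absolute value at most $2n^2$. So $|w|\le2n^2$, by summation by parts. On an edge $f=(x,x')$ of the policy,
$$w(x)-w(x')=r_f-g(x')-(1-\gamma)w(x').$$
If $v$ and $v'$ reach the same cycle, sum this identity along their walks to a common node. The discounted appraisals then differ by $D$, up to an error of $8n^3(1-\gamma)$. If they reach different cycles, the appraisals differ by $\gamma D/(1-\gamma)$, up to an error of $2n+4n^2$. For large $n$ we have $1-\gamma\le\tau/(20n^3)$, so in both cases the difference has the sign of $D$.
\end{proof}

\begin{theorem}
Theorem~\ref{thm:main} holds for the discounted algorithm, simultaneously for all $\gamma\in[1-2^{-n^2},1)$. If $\nu$ has density at most $\kappa$, where $\kappa\ge1$, then Theorem~\ref{thm:additive} holds for all $\gamma\in[1-2^{-n^2}/\kappa,1)$. The same lower bounds hold for all-switches strategy iteration on deterministic two-player games.
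\end{theorem}
\begin{proof}
Our graphs have $O(n)$ edges, and $\|r\|_\infty\le n$ except with probability $e^{-\Omega(n^2)}$. Apply Lemma~\ref{lmm:discount} and decrease $c$. A deterministic MDP is a game in which the opponent has no choices, and on such a game all-switches strategy iteration is Howard's algorithm.
\end{proof}

By~\cite{ye,hmz}, any superpolynomial lower bound requires $1/(1-\gamma)$ to be superpolynomial.

\section{Conclusion}
We have shown that random rewards do not make Howard's algorithm polynomial on deterministic MDPs. The Pareto bound rules out every long improving sequence of cycles that is fixed in advance. However, the algorithm can carry information from one cycle to the next, and this is enough to compute such a sequence from the noise. In particular, the polynomial smoothed bounds known for variants of policy iteration do not extend to the original rule.

Two questions remain. First, our exponent $c$ is small, and we do not know whether the smoothed complexity is $2^{\Omega(n)}$. Second, some implementations keep only the best cycle of a policy and reconnect all nodes to it before the next iteration. Our proof does not cover this modification, and it would be interesting to determine its smoothed complexity.

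\end{document}
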